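\documentclass[a4paper,11pt]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}

\newcommand{\algofont}[1]{\textnormal{\sffamily#1}}
\newcommand{\algphase}{\algofont{Phase}}
\newcommand{\algmain}{\algofont{SharedGrammar}}
\newcommand{\algradix}{\algofont{RadixSort}}
\newcommand{\Ocomp}{{\mathcal O}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}[1]{\lVert #1\rVert}
\newcommand{\F}{\mathbb{F}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{A sublogarithmic approximation of smallest grammar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic linear-time algorithm that approximates the smallest grammar within a factor
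$\Ocomp(\log(N/g)/\log\log(N/g))$, where $N$ is the length of the input word and $g$ is the size of its smallest grammar.
The best ratio known so far, even in polynomial time, was $\Ocomp(\log(N/g))$.
The algorithm parses the word in phases, but creates nonterminals only once per $\Theta(\log\log(N/g))$ phases.
It bridges the skipped phases with a dictionary of frequent subwords,
and the analysis charges the failures of this dictionary to the rules of an optimal grammar.
We also show that the new ratio is optimal up to a constant factor, for all polynomial-time algorithms and already for binary words,
assuming that learning sparse parities with noise is subexponentially hard.
The corresponding assumption for ordinary parities excludes the ratio $\log^{1-\varepsilon}N$ for every $\varepsilon>0$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Grammar based compression}
A word can be stored as a context-free grammar that generates this word and nothing else.
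Such a description may be exponentially shorter than the word, and many algorithms can work on it directly.
The \emph{smallest grammar problem} asks for the shortest description of this kind.
Charikar et~al.~\cite{Charikar} showed that it is \textsf{NP}-hard to approximate within a certain constant factor slightly larger than $1$.
Thus the main question about the problem is which approximation ratio can be achieved efficiently.

\subsection*{Previous approximation algorithms}
Let $N$ be the length of the word, $g$ the size of its smallest grammar and $\ell$ the size of its LZ77 factorisation.
The ratio $\Ocomp(\log(N/g))$ is due to Rytter~\cite{Rytter} and to Charikar et~al.~\cite{Charikar}.
Both convert the factorisation into a balanced grammar of size $\Ocomp(\ell\log(N/\ell))$ and use the inequality $\ell\le g$.
Sakamoto~\cite{Sakamoto} and Je\.z~\cite{JezRecompression} attained the same ratio by repeated replacement of pairs and repetitions of letters.
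Je\.z~\cite{JezSimple} then gave a particularly simple linear-time algorithm, in which the factorisation guides the choice of the pairs.
To our knowledge, no asymptotically better ratio has been obtained since.

Two obstacles to an improvement are known.
The first is that $\ell$ is too weak a lower bound on $g$.
Bille et~al.~\cite{Bille} recently constructed binary words with $g=\Omega(\ell\log N)$, even for factorisations without self-references.
So no analysis that compares the output only with $\ell$ can give the ratio $o(\log N)$.

The second obstacle concerns addition chains.
As observed in~\cite{Charikar}, a grammar for a list of powers of one letter is essentially an addition chain containing their exponents.
A ratio $o(\log N/\log\log N)$ would therefore improve on Yao's method from 1976~\cite{Yao} for constructing such chains.
This has been regarded as evidence of difficulty, but it is not a hardness result.
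Lower bounds $\Omega(\log N/\log\log N)$ are known for particular compressors,
such as \algofont{RePair}~\cite{Bannai} and \algofont{Greedy}~\cite{Hucke}.
We know of no earlier superconstant lower bound that applies to all efficient algorithms.

\subsection*{Contribution of this paper}
We overcome the first obstacle and show that, under a cryptographic assumption, the second one is real.
Put $\rho(x)=\log x/\log\log x$ for $x\ge16$ and $\rho(x)=2$ for smaller $x$; logarithms are binary.
We present a deterministic linear-time algorithm with approximation ratio $\Ocomp(\rho(N/g))$, for all words and all values of $g$
(Theorem~\ref{thm:upper}).
We then show that there is a constant $c>0$ such that no polynomial-time algorithm has ratio $c\rho(N)$,
unless learning parities with noise (LPN) with sparse equations can be solved in subexponential time (Theorem~\ref{thm:lower}).
The same theorem gives weaker bounds from ordinary LPN and from polynomial hardness of sparse LPN.
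The upper bound is unconditional.
The lower bounds rest on average-case assumptions, and we do not obtain them from $\mathsf{P}\ne\mathsf{NP}$.

The parsing that we use is a variant of Je\.z's recompression~\cite{JezRecompression} in which only short letters are replaced.
This restriction comes from~\cite{BGP,KRRW}.
Bounds on the number of different letters in such parsings appear in~\cite{KNP,KK},
and Kempa and Kociumaka~\cite{KK} construct one deterministically from LZ77.
We need an additional second-moment bound, so we prove all the required properties.
Long repetitions are handled by writing exponents in a large base, as done by Brauer~\cite{Brauer} and Yao~\cite{Yao}.
The new ingredients of the upper bound are a covering property of arbitrary grammars (Lemma~\ref{lem:cover})
and the dictionary that exploits it without knowing the grammar.
The lower bound follows the familiar principle that pseudorandomness makes minimisation hard~\cite{RR,KC}.
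Its new ingredient is a pseudorandom list of integers with an addition chain of linear length.

\subsubsection*{Note on computational model}
We work on a RAM with words of $\Theta(\log N)$ bits.
As in~\cite{JezSimple}, input letters are integers bounded by a polynomial in $N$, so that \algradix{} sorts them in linear time.
We make no attempt to optimise the constants, which are large.

\section{Notions}
The input word is $w$ and $N=|w|\ge2$. Subwords are always contiguous.
A \emph{position} is one of the gaps $0,1,\ldots,N$, and $w(x,y]$ is the subword between positions $x$ and $y$.
The distance of this occurrence from a position is the distance of the interval $[x,y]$ from it.

\subsection*{LZ77 factorisation}
An LZ77 factorisation splits $w$ into pieces, each of which is a single letter or has another occurrence starting further to the left.
We fix one with the least number $\ell$ of pieces; it can be computed in linear time~\cite{CIS}.
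The $\ell+1$ ends of the pieces, including $0$ and $N$, are called \emph{cuts}.
Every nonempty subword of $w$ has an occurrence at distance $0$ from a cut, namely the leftmost one.

\subsection*{SLP}
A \emph{straight-line programme} (SLP) is an acyclic grammar with one rule, $X\to a$ or $X\to YZ$, for each nonterminal $X$.
The word generated by $X$ is $\val(X)$.
The \emph{size} of an SLP is its number of rules, and $g=g(w)$ is the least size of an SLP for $w$.
Allowing longer rules and measuring their total length changes $g$ only by a constant factor.
To \emph{build} a word means to create a nonterminal generating it.
A concatenation of $k$ words that are already built can be built with $k-1$ rules.

Put $\Lambda=2+\log(N/\ell)$. We use the known inequalities~\cite{Rytter,JezSimple}
\begin{equation}\label{eq:known}
\ell\le g=\Ocomp(\ell\Lambda).
\end{equation}

\section{Intuition}

\subsection*{Skipping phases}
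Algorithms based on pairing have about $\Lambda$ phases and spend $\Ocomp(\ell)$ rules in each.
We group the phases into \emph{stages} of $\log B$ phases, where $B$ is a small power of $\Lambda$.
A stage begins with letters that stand for about $L$ input letters and ends with $\Ocomp(\ell)$ different letters that stand for about $BL$.
We would like to build each of the latter with $\Ocomp(1)$ rules instead of $\log B$.
This is not always possible, so we have to show that the optimal grammar pays when we fail.

\subsection*{Covering}
A rule $X\to YZ$ matters mainly at the scales of the lengths of $\val(Y)$ and $\val(Z)$.
At a scale $L$, we show that each subword of length $\Ocomp(BL)$ consists of two words from a set $Q$ and three gaps of length $\Ocomp(L)$.
The sets $Q$ for \emph{all} scales together have only $\Ocomp(Bg)$ elements.

\subsection*{Using a dictionary}
The algorithm does not know $Q$.
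It simply builds every subword that is short or is shared by at least $B^3$ of the words needed in the stage.
A frequent element of $Q$ is then available, up to its ends.
An infrequent one spoils fewer than $B^3$ words, and we build each of them with $\Ocomp(B)$ rules.
The total cost is $\Ocomp(\ell\Lambda/\log B+B^5g)$.
For this to work, all occurrences of an element of $Q$ must be parsed alike, except near their ends.

\section{The algorithm}

\subsection*{Parameters}
Let $K=512$ and let $B=2^b$ be the least power of two with $B\ge\max(2K,\Lambda^{1/6})$.
Put $L_j=B^j$ and let $J$ be the largest integer with $L_J\le N/\ell$. Then
\begin{equation}\label{eq:param}
J=\Ocomp(\Lambda/\log\Lambda),\qquad B=\Ocomp(\Lambda^{1/6}),\qquad N/L_J<\ell B .
\end{equation}

\subsection*{Parsing}
We transform $w$ in \emph{steps}.
A step replaces some disjoint subwords of the current word by fresh letters, using the same letter for equal subwords.
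Thus every letter $a$ has a \emph{value} $\val(a)$, which is a subword of $w$, and we extend $\val$ to words.
For a word $t$ we write $|t|$ for its number of letters and call $\spn t=|\val(t)|$ its \emph{span}.
The current word always has value $w$.
The positions of $w$ at which its letters begin or end are its \emph{boundaries}.

The steps are grouped into phases $i=1,\ldots,Jb$. We put $w_0=w$ and write $w_i$ for the word after phase $i$.
In phase $i$ a letter is \emph{active} if its span is at most $2^i$, and a boundary is active if it separates two active letters.

For $0\le i\le Jb$ divide the positions into \emph{$i$-cells}: cell number $c$ consists of the positions $x$ with $\lfloor x/2^i\rfloor=c$.
Let $\dist_i(c)$ be the least $|c-c'|$ over the $i$-cells $c'$ that contain a cut, and put
\[
\omega_i(c)=\left\lceil\frac{N}{(1+\dist_i(c))^2}\right\rceil+\ell\,2^i .
\]
Let $\gamma_i(c)$ be the number of boundaries of $w_{i-1}$ in the $i$-cell $c$.
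Throughout phase $i$, every boundary in $c$ has \emph{weight} $\omega_i(c)\gamma_i(c)$.
The phase is given in Algorithm~\ref{alg:phase}.

\begin{algorithm}[h]
\caption{\algphase$(i)$}\label{alg:phase}
\begin{algorithmic}[1]
\For{$16$ rounds}
\State replace each maximal repetition $a^e$, with $a$ active and $e\ge2$, by a letter \Comment{Repetition step}
\State split the active letters into \emph{left} and \emph{right} ones, so that the boundaries with a left letter before them and a right letter after them have at least $1/4$ of the weight of all active boundaries\label{line:split}
\State replace each pair $aa'$, with $a$ left and $a'$ right, by a letter \Comment{Pairing step}
\EndFor
\end{algorithmic}
\end{algorithm}

The split in line~\ref{line:split} is found greedily.
After a repetition step, every active boundary separates two different letters.
Assign the letters to the two sides one by one, each time separating at least half of the weight between the new letter and those already assigned.
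In the end at least half of the active weight is separated, and one of the two ways of naming the sides is as required.

\subsection*{Targets}
Put $u_j=w_{jb}$ for $0\le j\le J$.
In \emph{stage} $j$, where $0\le j<J$, the values of the letters of $u_j$ are already built, and we build those of $u_{j+1}$.
A letter of $u_{j+1}$ is \emph{new} if it does not occur in $u_j$.
By undoing the steps, we expand each new letter to a subword of $u_j$.

A letter of $u_h$ is \emph{big} (in $u_h$) if its span exceeds $KL_h$.
Consider a new big letter $P$ of $u_{j+1}$.
Pairing steps have so far created only letters of span at most $2L_{j+1}$, so $P$ replaced a repetition $a^e$ with $\spn a\le L_{j+1}$.
We call $a$ the \emph{root} of $P$.
Let $m=\lceil L_j/\spn a\rceil$. The \emph{chunk} of $P$ is the expansion $C$ of $a^m$ to a subword of $u_j$.
Then $L_j\le\spn C\le L_{j+1}$ and $P$ expands to
\begin{equation}\label{eq:power}
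C^{f}C',\qquad\text{where $f=\lfloor e/m\rfloor\ge1$ and $C'$ is a prefix of $C$ with $\spn{C'}<L_j$.}
\end{equation}

The set of \emph{targets} of stage $j$ consists of the expansions of the new letters that are not big and the chunks of those that are big.
Every target is a subword of $u_j$ of span at most $M_j:=KL_{j+1}$.

\subsection*{Dictionary}
The \emph{dictionary} of stage $j$ consists of those nonempty subwords of targets that satisfy at least one of the following conditions:
\begin{enumerate}[(D1)]
\item the subword is a single letter;
\item it has span at most $KL_j$;
\item it occurs in at least $B^3$ different targets.
\end{enumerate}
The dictionary is closed under taking nonempty subwords.
Hence we can build all its words in order of length, each with at most one rule, which appends the last letter.
We then split each target greedily, always taking the longest prefix of the remainder that is in the dictionary,
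and build the target from the resulting \emph{pieces}.

\subsection*{Powers}
It remains to build the new big letters.
For such a letter $P$ let $T(P)$ be the number of digits of the exponent $f$ from~\eqref{eq:power} in base $B$.
For a chunk $C$ let $T(C)$ be the largest $T(P)$ over the letters $P$ of this stage with chunk $C$.
We build the \emph{table} of the words $C^{\mu B^s}$ for $1\le\mu\le B$ and $0\le s<T(C)$, using at most $B\,T(C)$ rules.
The word $C'$ is empty or in the dictionary, by~(D2).
So $P$ is built with at most $T(P)$ further rules, by concatenating one table entry per nonzero digit of $f$, and then $C'$.

\subsection*{Algorithm}
The whole procedure is summarised in Algorithm~\ref{alg:main}. By construction, its output is an SLP for $w$.

\begin{algorithm}[h]
\caption{\algmain}\label{alg:main}
\begin{algorithmic}[1]
\State compute the LZ77 factorisation of $w$ and the parameters $B$, $J$
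\State create a rule for each input letter
\For{$j\gets0,\ldots,J-1$}
\State obtain $u_{j+1}$ from $u_j$ by \algphase$(jb+1)$, \ldots, \algphase$(jb+b)$
\State compute the targets and build the dictionary
\State build each target from its greedy split
\State build the tables and the new big letters
\EndFor
\State build $w$ by concatenating the letters of $u_J$
\end{algorithmic}
\end{algorithm}

\section{Analysis}

\subsection*{Parsing}
We first show that equal subwords are parsed alike.

\begin{lemma}\label{lem:consistent}
Let $v$ be the current word at any moment up to the end of phase $i$, and let $\alpha=64\cdot2^i$.
\begin{enumerate}[\upshape(1)]
\item Two subwords of $v$ with the same value are equal.
\item If $\alpha\le x,x'\le N-\alpha$ and $w(x-\alpha,x+\alpha]=w(x'-\alpha,x'+\alpha]$,
then $x$ is a boundary of $v$ if and only if $x'$ is.
\end{enumerate}
\end{lemma}
\begin{proof}
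We use induction on the steps.
In both kinds of steps, whether a boundary is erased depends only on the two letters next to it.

For (1), take two subwords with the same value and undo the last step.
The resulting subwords are equal by induction.
So the step erases the same inner boundaries in both and introduces the same letters.

For (2), note that initially the claim holds with radius $0$ in place of $\alpha$.
Suppose that it holds with radius $r$ before a step of phase $i'$, and that the contexts of $x$ and $x'$ agree with radius $r+2^{i'}$.
Then before the step $x+h$ is a boundary if and only if $x'+h$ is, whenever $|h|\le2^{i'}$.
If the step erases $x$, the two letters next to $x$ have span at most $2^{i'}$.
Hence the letters next to $x'$ have the same values and, by (1), are the same letters. So $x'$ is erased as well.
By symmetry, the claim holds after the step with radius $r+2^{i'}$.
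A phase has $32$ steps and $32\sum_{i'\le i}2^{i'}\le\alpha$.
\end{proof}

For $v$ and $\alpha$ as in the lemma and a subword $q=w(x,y]$, the \emph{core} of $q$ in $v$ with margin $\alpha$
is the word formed by the letters of $v$ that lie entirely in $(x+\alpha,y-\alpha]$. It may be empty.
By Lemma~\ref{lem:consistent}, neither the core nor its place inside $q$ depends on the occurrence of $q$.

Next we bound the density of boundaries. Let $\beta_i(c)$ be the number of boundaries of $w_i$ in the $i$-cell $c$.

\begin{lemma}\label{lem:density}
For $0\le i\le Jb$ we have $|w_i|=\Ocomp(N/2^i)$.
Moreover, for every $R\ge1$ the sum of $\beta_i(c)^2$ over the $i$-cells containing a position within distance $R2^i$ of a cut is $\Ocomp(R^2\ell)$.
\end{lemma}
\begin{proof}
We show that $\Phi_i:=\sum_c\omega_i(c)\beta_i(c)^2=\Ocomp(\ell N)$.
Both claims follow, because $\omega_i(c)\ge\ell2^i$ for all cells and $\omega_i(c)\ge N/(R+2)^2$ for the cells in the second claim.

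There are at most $2N/2^i$ cells, and $\sum_{h\in\mathbb Z}(1+|h|)^{-2}<3$. Therefore
\[
\sum_c\omega_i(c)\le3(\ell+1)N+\frac{2N}{2^i}(1+\ell2^i)=\Ocomp(\ell N).
\]
In particular $\Phi_0=\Ocomp(\ell N)$.

Let $i\ge1$. An $i$-cell $c$ is the union of at most two $(i-1)$-cells.
For each such cell $c'$ we have $1+\dist_{i-1}(c')\le2(1+\dist_i(c))$, and so $\omega_i(c)\le4\omega_{i-1}(c')$.
Also, $\gamma_i(c)^2\le2\sum_{c'}\beta_{i-1}(c')^2$.
Thus at the start of phase $i$ the total weight of the boundaries is
\[
\sum_c\omega_i(c)\gamma_i(c)^2\le8\Phi_{i-1}.
\]
An inactive boundary stays inactive during the phase, and each pairing step erases at least a quarter of the active weight.
Let $\sigma(c)\le\gamma_i(c)$ be the number of active boundaries in $c$ at the end of the phase.
Since $(3/4)^{16}<1/32$,
\[
\sum_c\omega_i(c)\sigma(c)^2\le\sum_c\omega_i(c)\gamma_i(c)\sigma(c)\le\Phi_{i-1}/4 .
\]
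A cell has at most four inactive boundaries: one left end of an inactive letter, one right end, and the positions $0$ and $N$.
Hence $\beta_i(c)^2\le2\sigma(c)^2+32$, and $\Phi_i\le\Phi_{i-1}/2+\Ocomp(\ell N)$. The bound on $\Phi_i$ follows.
\end{proof}

\begin{lemma}\label{lem:few}
Every nonempty subword of $w_i$ has an occurrence in $w_i$ within distance $64\cdot2^i$ of a cut.
The word $w_i$ has $\Ocomp(\ell)$ different letters and $\Ocomp(\ell)$ different subwords of span at most $K2^i$.
\end{lemma}
\begin{proof}
Let $\alpha=64\cdot2^i$ and let a subword $t$ of $w_i$ occupy $(x,y]$.
If $x<\alpha$ or $y>N-\alpha$, this occurrence is close enough to the cut $0$ or $N$.
Otherwise $t$ is the core of $w(x-\alpha,y+\alpha]$, and the latter word has an occurrence at distance $0$ from a cut.
This proves the first claim.

Choose such an occurrence for every letter.
At most $\ell+1$ of them contain a cut.
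Each of the others has an end within distance $\alpha$ of a cut, and there are $\Ocomp(\ell)$ such boundaries by Lemma~\ref{lem:density}.

Similarly, a subword of span at most $K2^i$ is determined by two boundaries within distance $(K+64)2^i$ of a cut,
in cells whose numbers differ by at most $K$.
Summing over the cells that contain positions this close to a cut, the number of such pairs is at most
\[
\sum_{|c-c'|\le K}\beta_i(c)\beta_i(c')\le(2K+1)\sum_c\beta_i(c)^2=\Ocomp(\ell).\qedhere
\]
\end{proof}

\subsection*{Covering}
The next lemma is where the optimal grammar enters. The algorithm never computes the sets $Q_j$.

\begin{lemma}\label{lem:cover}
There are sets $Q_0,\ldots,Q_{J-1}$ of subwords of $w$, with $\sum_j|Q_j|=\Ocomp(Bg)$, such that
every subword of $w$ of length at most $M_j$ can be written as
\[
v_0\,q_1\,v_1\,q_2\,v_2,
\]
where $|v_0|,|v_1|,|v_2|<2L_j$ and each of $q_1,q_2$ is empty or belongs to $Q_j$.
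\end{lemma}
\begin{proof}
Fix a smallest SLP for $w$.
The \emph{label} of a nonterminal $X$ is $a$ if its rule is $X\to a$, and $\val(Y)$ if its rule is $X\to YZ$.
Let $y(X)$ be the length of the label.

Fix $j$ and write $L=L_j$ and $M=M_j$. Define
\[
\pi(X)=\begin{cases}
a&\text{if }X\to a,\\
\val(Y)\,\pi(Z)&\text{if }X\to YZ\text{ and }y(X)<M,\\
\pi(Y)&\text{if }X\to YZ\text{ and }y(X)\ge M.
\end{cases}
\]
By induction, $\pi(X)$ is a prefix of $\val(X)$ of length at least $\min(M,|\val(X)|)$.
To each $X$ with $y(X)<M$ assign the interval of integers
\[
I(X)=\bigl(|\pi(X)|-y(X),\,|\pi(X)|\bigr].
\]
Given a residue $r$ modulo $L$, \emph{mark} such an $X$ if $I(X)$ contains a number congruent to $r$.
This happens for $\min(L,y(X))$ residues. So we can fix $r$ for which the number of marked nonterminals is at most
\begin{equation}\label{eq:marked}
\sum_{X\colon y(X)<M_j}\min\bigl(1,y(X)/L_j\bigr).
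\end{equation}
For each marked $X$, put into $Q_j$ the nonempty prefixes of $\pi(X)$ whose length is at most $M$ and is divisible by $L$.
There are at most $KB$ of them.

We claim that for every nonterminal $X$, every prefix $p$ of $\val(X)$ with $|p|\le M$ has the form $vqv'$,
where $|v|,|v'|<L$ and $q$ is empty or in $Q_j$.
This is trivial if $|p|<L$, so let $|p|\ge L$. Note that $p$ is a prefix of $\pi(X)$.
Unfolding the definition, we write $\pi(X)$ as the concatenation of the labels of nonterminals $X_1,\ldots,X_k$ with $y(X_s)<M$,
in such a way that $\pi(X_s)$ is the concatenation of the labels of $X_s,\ldots,X_k$.
The intervals $I(X_1),\ldots,I(X_k)$ partition $(0,|\pi(X)|]$.
One of the $L$ largest integers in this range is congruent to $r$, and it belongs to some $I(X_s)$.
Then $X_s$ is marked and $\pi(X)=v\,\pi(X_s)$ with $|v|<L$.
So $p$ is $v$ followed by a prefix of $\pi(X_s)$.
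Rounding the length of this prefix down to a multiple of $L$ proves the claim.

Add to $Q_j$ the words given by the mirror image of this construction, so that the claim also holds for suffixes.
Every subword of $w$ of length at least $2$ is a suffix of $\val(Y)$ followed by a prefix of $\val(Z)$, for some rule $X\to YZ$;
take the lowest node of the derivation tree above one of its occurrences.
Applying the claim to both parts gives the required form. Shorter subwords can be taken as $v_0$.

It remains to sum~\eqref{eq:marked} over $j$. The number $y(X)$ does not depend on $j$.
Since $K<B$, at most two indices $j$ satisfy $L_j\le y(X)<KBL_j$.
The indices with $L_j>y(X)$ contribute a geometric series with sum at most $2$.
So each nonterminal contributes at most $4$, and the same holds in the mirror construction. Hence $\sum_j|Q_j|\le8KBg$.
\end{proof}

\subsection*{Number of rules}
We bound separately the cost of the targets and the cost of the powers.

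\begin{lemma}\label{lem:targets}
In stage $j$ there are $\Ocomp(\ell)$ targets, and the sum of $|t|^2$ over the targets $t$ is $\Ocomp(B^3\ell)$.
The dictionary has $\Ocomp(\ell)$ words, and the greedy splits have $\Ocomp(\ell+B^4|Q_j|)$ pieces in total.
\end{lemma}
\begin{proof}
Each letter of $u_{j+1}$ gives at most one target, so there are $\Ocomp(\ell)$ targets by Lemma~\ref{lem:few}.

For each target $t$ choose a letter of $u_{j+1}$ that gives it, and an occurrence of this letter within distance $64L_{j+1}$ of a cut.
Inside it choose an occurrence of $t$ in $u_j$ within the same distance of this cut.
This is the whole letter or, if $t$ is a chunk, $m$ consecutive copies of the root closest to the cut.
The chosen occurrences $(x_t,y_t]$ are disjoint.
Each of them lies entirely within distance $(K+64)BL_j$ of a cut and meets at most $KB+1$ of the $jb$-cells.
Let $\beta^t(c)$ be the number of boundaries of $u_j$ in $c\cap(x_t,y_t]$.
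Then $|t|=\sum_c\beta^t(c)$ and $\sum_t\beta^t(c)\le\beta_{jb}(c)$.
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:density} with $R=(K+64)B$,
\[
\sum_t|t|^2\le(KB+1)\sum_c\sum_t\beta^t(c)^2=\Ocomp(B^3\ell).
\]

A target $t$ has at most $|t|^2$ nonempty subwords, so $\Ocomp(\ell)$ words satisfy (D3).
By Lemma~\ref{lem:few}, $\Ocomp(\ell)$ words satisfy (D1) or (D2).

Two consecutive pieces of a greedy split have total span greater than $KL_j$, as otherwise their concatenation would be in the dictionary.
So every target has $\Ocomp(B)$ pieces.

Consider cores in $u_j$ with margin $64L_j$.
Call $q\in Q_j$ \emph{rare} if its core is nonempty and occurs in fewer than $B^3$ targets.
Call a target \emph{bad} if it contains the core of a rare word.
There are at most $B^3|Q_j|$ bad targets, and together they have $\Ocomp(B^4|Q_j|)$ pieces.
We finish by showing that any other target $t$ has at most $11$ pieces.

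Fix an occurrence of $t$ in $u_j$ and write $\val(t)=v_0q_1v_1q_2v_2$ as in Lemma~\ref{lem:cover}.
The cores of $q_1$ and $q_2$ are subwords of $t$.
Since $t$ is not bad, each of them is empty or satisfies (D3).
Extend the interval occupied by each of $v_0,v_1,v_2$ by $64L_j$ in both directions.
Every letter of $t$ outside the two cores overlaps one of the three resulting intervals, each of which is shorter than $130L_j$.
The letters of $t$ contained in one such interval form a word that is empty or satisfies (D2).
At most two further letters overlap the interval, and they satisfy (D1).
Thus $t$ is covered by at most $2+3\cdot3=11$ occurrences of dictionary words.
Since the dictionary is closed under subwords, the first $k$ greedy pieces cover at least as long a prefix of $t$
as any $k$ such occurrences do, by induction on $k$.
\end{proof}

\begin{lemma}\label{lem:powers}
Over all stages, the tables and the new big letters use $\Ocomp(\ell J+B^2g)$ rules.
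\end{lemma}
\begin{proof}
For a new big letter $P$ of $u_{j+1}$ let
\[
H(P)=\{h\ge j+1:\spn P>KL_h\}.
\]
This set contains $j+1$.
By~\eqref{eq:power} we have $\spn P\ge L_{j+T(P)-1}>KL_{j+T(P)-2}$, so $|H(P)|\ge T(P)-2$.
Hence $T(P)\le3|H(P)|$.

Let $\mathcal P_h$ be the set of letters $P$, from all stages, with $h\in H(P)$.
Inactive letters are not replaced, so all letters in $\mathcal P_h$ occur in $u_{\min(h,J)}$.
For $h<J$ this gives $|\mathcal P_h|=\Ocomp(\ell)$, by Lemma~\ref{lem:few}.
For $h\ge J$ it gives $|\mathcal P_h|\le N/L_h$, and so $\sum_{h\ge J}|\mathcal P_h|\le2\ell B$ by~\eqref{eq:param}.
Therefore $\sum_PT(P)=\Ocomp(\ell J+\ell B)$, which bounds the cost of the letters themselves.

For the tables, regard chunks from different stages as different.
We claim that for $1\le h<J$ the letters in $\mathcal P_h$ have at most $|Q_h|$ different chunks.
Apply Lemma~\ref{lem:cover}, with index $h$, to the prefix of length $KL_h$ of the value of $P\in\mathcal P_h$.
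It shows that $\val(P)$ contains a word $q\in Q_h$ with $|q|\ge(K-6)L_h/2=253L_h$.
It suffices to prove that two letters $P,P'\in\mathcal P_h$ that contain the same such $q$ have the same chunk.

Suppose that $P$ was created no later than $P'$. Let $a$ be its root and $v$ the word just before the step that created $P$.
As $\spn a\le L_h$, the core of $q$ in $v$ with margin $64L_h$ is a power of $a$ of span at least $(253-128-2)L_h>2L_h$.
In particular, it has at least two letters.
The same core occurs in $v$ inside the interval occupied by an occurrence of $P'$ in $u_h$.
In the step that creates $P$, this occurrence of the core becomes part of a letter with root $a$ and span greater than $L_h$.
That letter stays inactive until the end of phase $hb$, so it is $P'$.
Thus $P$ and $P'$ were created in the same step from the same root, and they have the same chunk. This proves the claim.

For each chunk $C$ we have $T(C)\le3|H(P)|$ for some letter $P$ with this chunk. Consequently,
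\[
\sum_CT(C)\le3\Bigl(\sum_{h<J}|Q_h|+\sum_{h\ge J}|\mathcal P_h|\Bigr)=\Ocomp(Bg),
\]
and the tables use $\Ocomp(B^2g)$ rules.
\end{proof}

We can now put the estimates together.

\begin{theorem}\label{thm:upper}
\algmain{} is deterministic, runs in time $\Ocomp(N)$ and returns an SLP for $w$ of size
\[
\Ocomp\Bigl(\ell\,\frac{\Lambda}{\log\Lambda}+g\,\Lambda^{5/6}\Bigr),\qquad\text{where }\Lambda=2+\log(N/\ell).
\]
Its approximation ratio is $\Ocomp(\rho(N/g))$, that is, $\Ocomp(\log(N/g)/\log\log(N/g))$ for $N/g\ge16$ and constant otherwise.
\end{theorem}
\begin{proof}
The input letters need at most $\ell$ rules.
The final concatenation needs fewer than $|u_J|=\Ocomp(\ell B)$ rules, by Lemma~\ref{lem:density} and~\eqref{eq:param}.
By Lemmas~\ref{lem:cover}--\ref{lem:powers}, the stages use
\[
\Ocomp\Bigl(\ell J+B^4\sum_j|Q_j|+B^2g\Bigr)=\Ocomp(\ell J+B^5g)
\]
rules. Now~\eqref{eq:param} gives the stated size, which is $\Ocomp(g\Lambda/\log\Lambda)$ since $\ell\le g$.
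By~\eqref{eq:known} we have $\Lambda\le\log(N/g)+\log\Lambda+\Ocomp(1)$.
Hence $\Lambda=\Ocomp(\log\max(16,N/g))$, and the ratio is $\Ocomp(\rho(N/g))$.

We turn to the running time.
We store the current word together with its boundaries.
Using \algradix, after each step we number its letters by consecutive integers, keeping pointers to their permanent records.
Then each step, including the greedy choice of sides, takes time linear in the length of the current word.
The weights have $\Ocomp(\log N)$ bits.
They are computed by sweeps over the cuts, cells and boundaries, in time $\Ocomp(\ell+N/2^i+|w_{i-1}|)$ for phase $i$.
Since $\ell\le N/2^i$, Lemma~\ref{lem:density} shows that phase $i$ takes time $\Ocomp(N/2^i)$. So all phases take time $\Ocomp(N)$.

In stage $j$ we read the targets from $u_j$, using one occurrence of each new letter. This takes time $\Ocomp(|u_j|)$.
Words over consecutive integers can be sorted in time linear in their total length and the size of the alphabet~\cite{AHU}.
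In this way we remove repeated targets, sort all suffixes of the targets and construct the trie of these suffixes.
Every occurrence of a subword in a target receives a pointer to its node.
For each node we compute its span and the number of different targets that contain it.
This identifies the dictionary and gives the greedy splits, in time $\Ocomp(|u_j|+B^3\ell)$ by Lemma~\ref{lem:targets}.
The powers take time proportional to the bound in Lemma~\ref{lem:powers}.
By~\eqref{eq:known} and~\eqref{eq:param}, the total is
\[
\Ocomp(N+JB^3\ell+B^2g)=\Ocomp(N+\ell\Lambda^2)=\Ocomp(N).\qedhere
\]
\end{proof}

\section{The lower bound}

\subsection*{Assumptions}
Let $A$ be a random binary matrix with $d$ columns.
The LPN problem with noise $\eta$ is to distinguish $(A,Ax+e\bmod2)$ from $(A,u)$.
Here $x$ and $u$ are uniform binary vectors, and the entries of $e$ are independently equal to $1$ with probability $\eta$.
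The \emph{advantage} of a randomised algorithm is the difference between its acceptance probabilities in the two cases.
We use the following assumptions separately.
\begin{description}
\item[Sparse LPN]
There are constants $k\ge3$ and $\delta\in(0,1)$ with the following property.
Let $A$ have $\lceil d^{1+\delta}\rceil$ independent rows, each uniform among the vectors with exactly $k$ ones, and let $\eta=d^{-\delta}$.
Then no algorithm running in time $2^{d^\delta}$ has advantage at least $d^{-\delta}$ for infinitely many $d$.
\item[Ordinary LPN]
There is a constant $\delta\in(0,1)$ with the following property.
Let $A$ be a uniform matrix with $d^{10}$ rows and let $\eta=d^{-\delta}$.
Then no algorithm running in time $2^{d^\delta}$ has advantage at least $d^{-11}$ for infinitely many $d$.
\end{description}
The constant $\delta$ may be arbitrarily small.
LPN was introduced as a cryptographic assumption in~\cite{BFKL}.
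For its low-noise and sparse versions see~\cite{Alekhnovich,ABW,RVV}.

\subsection*{From circuits to words}
A \emph{linear circuit} has $q$ inputs, $p$ outputs, the constant $0$, and $s$ gates, each of which adds two values.
Let its depth be at most $D$.
Over the integers it computes a nonnegative matrix $\tilde A$ with row sums at most $2^D$.
Over $\F_2$ it computes the matrix $A=\tilde A\bmod2$.
For a vector $y$ of $p$ integers from $[0,2^n)$ define the binary word
\[
W(y)=\prod_{i=1}^p a^{\,y_i+2^{n+D}}\#.
\]
Its length is between $2^n$ and $p\,2^{n+D+1}$.

We say that $y$ is \emph{planted} if $y=(\tilde Ax+e)\bmod2^n$, where $x$ is a uniform vector of $q$ integers from $[0,2^n)$,
and $e$ is a vector of $p$ such integers whose $pn$ bits are independently equal to $1$ with probability $\eta$.

\begin{lemma}\label{lem:gap}
If $y$ is planted, then $g(W(y))=\Ocomp(s+qn+p(D+1))$ with probability at least $1-n\eta$.
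If $y$ is uniform and $pn$ is sufficiently large, then $g(W(y))>pn/(4\log(pn))$ with probability at least $1-2^{-pn/4}$.
\end{lemma}
\begin{proof}
Let $y$ be planted. By Markov's inequality, with probability at least $1-n\eta$ the entries of $e$ have at most $p$ ones in total.
Assume that this is the case.
We build powers of $a$, so that concatenation adds the exponents; the exponent $0$ needs no rule.
First we obtain the exponents $1,2,4,\ldots,2^{n+D}$ by doubling.
From them we obtain the entries of $x$, with at most $qn$ rules.
Following the circuit, we obtain the entries of $\tilde Ax$ with at most $s$ rules.
At most $p$ more rules give the entries of $z=\tilde Ax+e$.
Now $z_i=y_i+h_i2^n$ with $0\le h_i\le2^D$, so
\[
y_i+2^{n+D}=z_i+(2^D-h_i)2^n .
\]
The last term is a sum of at most $D+1$ of the powers of two obtained at the start.
Finally, $\Ocomp(p)$ rules concatenate the powers and the separators.

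For the second claim let $G=pn/(4\log(pn))$.
There are at most $G(G^2+2)^G\le2^{3G\log G}\le2^{3pn/4}$ SLPs of size at most $G$ over two letters,
while the $2^{pn}$ words $W(y)$ are all different.
\end{proof}

The next lemma says that the carries do not reveal that $y$ is planted.
Liu et~al.~\cite{LWYY} proved reductions of this kind between LPN over $\F_2$ and over $\mathbb Z_{2^n}$.
We include the short argument for the form that we need.

\begin{lemma}\label{lem:hybrid}
Consider any distribution of linear circuits.
Suppose that an algorithm, given the circuit, distinguishes a planted $y$ from a uniform one with advantage $\gamma$.
Then one call to it and polynomial additional time suffice, given the circuit, to solve LPN with matrix $A$ and noise $\eta$ with advantage $\gamma/n$.
\end{lemma}
\begin{proof}
Write $x=\sum_{i<n}2^ix^{(i)}$ and $e=\sum_{i<n}2^ie^{(i)}$ with binary vectors $x^{(i)}$, $e^{(i)}$.
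For $0\le r\le n$ put $S_r=\sum_{i<r}2^i(\tilde Ax^{(i)}+e^{(i)})$.
Let $\mathcal H_r$ be the distribution of $(S_r+2^rU)\bmod2^n$, where $U$ is an independent uniform vector modulo $2^n$.
Then $\mathcal H_0$ is uniform and $\mathcal H_n$ is planted.

Given a binary challenge vector $v$, choose $r\in\{0,\ldots,n-1\}$ uniformly, sample $S_r$ and $U$, and run the algorithm on
\[
(S_r+2^rv+2^{r+1}U)\bmod2^n .
\]
If $v$ is uniform, then $v+2U$ is uniform modulo $2^{n-r}$, and this vector has distribution $\mathcal H_r$.
If $v=(Ax^{(r)}+e^{(r)})\bmod2$, then $v=\tilde Ax^{(r)}+e^{(r)}-2h$ for an integer vector $h$ that is independent of $U$.
The vector then equals $S_{r+1}+2^{r+1}(U-h)$ modulo $2^n$, and so it has distribution $\mathcal H_{r+1}$.
Averaging over $r$, the differences of the acceptance probabilities telescope to $\gamma/n$.
\end{proof}

For ordinary LPN we also need fast rectangular matrix multiplication.
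Coppersmith~\cite{Coppersmith} (see also~\cite{LeGall}) showed that over any field the product of an $m\times\lfloor m^{0.1}\rfloor$ matrix
and an $\lfloor m^{0.1}\rfloor\times m$ matrix has bilinear rank $m^{2+o(1)}$.

\subsection*{Hardness}
We say that a randomised algorithm \emph{estimates $g$ within} $f(N)$ if, for every sufficiently long binary word,
it outputs a number between $g$ and $f(N)g$ with probability at least $2/3$.
An algorithm that constructs a grammar with ratio $f(N)$ is a special case.

\begin{theorem}\label{thm:lower}
\leavevmode
\begin{enumerate}[\upshape(1)]
\item Under the sparse LPN assumption there is $c>0$ such that no polynomial-time algorithm estimates $g$ within $c\log N/\log\log N$.
\item If the sparse LPN assumption holds just for polynomial-time algorithms, then no polynomial-time algorithm estimates $g$ within a constant.
\item Under the ordinary LPN assumption, for every $\varepsilon\in(0,1)$ no polynomial-time algorithm estimates $g$ within $\log^{1-\varepsilon}N$.
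\end{enumerate}
\end{theorem}
\begin{proof}
In each case we choose a circuit and a number $n$ with $n\eta=o(1)$, such that the two bounds of Lemma~\ref{lem:gap}
differ by more than the assumed approximation ratio.
Run the estimator on $W(y)$ and accept if its answer is at most $pn/(4\log(pn))$.
A planted $y$ is accepted with probability at least $2/3-o(1)$ and a uniform one with probability at most $1/3+o(1)$.
So the advantage is at least $1/4$ for large $d$.
By Lemma~\ref{lem:hybrid} we solve LPN for the matrix of the circuit with advantage $1/(4n)$.
In all three cases $\log N=\Theta(n)$ and $\log d=\Ocomp(n)$, so this takes time $2^{\Ocomp(n)}$.

For (1), take the circuit that sums the $k$ inputs of each row of $A$ separately.
Then $q=d$, $p=\lceil d^{1+\delta}\rceil$, $s\le kp$ and $D=k$.
Let $n=\lfloor d^{\delta/2}\rfloor$, so that $qn\le p$.
The bounds of Lemma~\ref{lem:gap} are $\Ocomp(p)$ and $\Omega(pn/\log n)$, with constants that depend only on $k$ and $\delta$.
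Since $\log N=(1+o(1))n$, their quotient exceeds $c\log N/\log\log N$ for a suitable $c=c(k,\delta)>0$.
For large $d$ the time $2^{\Ocomp(n)}$ is below $2^{d^\delta}$ and the advantage $1/(4n)$ is above $d^{-\delta}$, contrary to the assumption.

For (2), use the same circuit with $n=\lceil\kappa\log d\rceil$ for a constant $\kappa\ge1$.
The bounds are now $\Ocomp(p)$ and $\Omega(\kappa p)$, with constants independent of $\kappa$.
So their quotient exceeds any given constant when $\kappa$ is large enough.
The time is polynomial in $d$, and again $1/(4n)>d^{-\delta}$.

For (3), let $\theta=\varepsilon\delta/4$.
By Coppersmith's theorem there are a constant $r\ge2$ and a bilinear algorithm over $\F_2$
that multiplies an $r^{10}\times r$ matrix by an $r\times r^{10}$ matrix with at most $r^{20+\theta}$ multiplications.
Let $d=r^h$ and apply this algorithm recursively to the product $AX$, where $A$ is the $d^{10}\times d$ matrix of the LPN instance
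and $X$ is a $d\times d^{10}$ matrix of variables.
The $i$-th level of the recursion has at most $r^{(20+\theta)i}$ subproblems, each with $\Ocomp(r^{20(h-i)})$ additions arranged in constant depth.
Since $A$ is given, every multiplication is by a known constant $0$ or $1$ and needs no gate.
We obtain, in polynomial time, a linear circuit with
\[
q=d^{11},\qquad p=d^{20},\qquad s=\Ocomp(p\,d^{\theta}\log d),\qquad D=\Ocomp(\log d).
\]
Over $\F_2$ its matrix is block-diagonal, with $d^{10}$ copies of $A$.

Let $n=\lfloor d^{\delta/2}\rfloor$.
The quotient of the bounds in Lemma~\ref{lem:gap} is $\Omega(n/(d^\theta\log^2d))=\Omega(n^{1-\varepsilon/2}/\log^2n)$,
which exceeds $\log^{1-\varepsilon}N$ for large $d$.
So we distinguish $d^{10}$ independent vectors $Ax+e\bmod2$, all with the same $A$, from uniform ones with advantage $1/(4n)$.
Given a single challenge, put it in a random one of the $d^{10}$ places,
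fill the earlier places with freshly sampled vectors $Ax+e\bmod2$ and the later ones with uniform vectors.
The differences telescope again, and the advantage is at least $1/(4nd^{10})>d^{-11}$, contrary to the assumption.
\end{proof}

The words used in part (1) have $g=\Ocomp(pn)$, which is polylogarithmic in $N$, and so $\log(N/g)=\Theta(\log N)$ for them.
Hence under sparse LPN the ratio of Theorem~\ref{thm:upper} is optimal up to a constant factor as a function of $N/g$, as well as of $N$.
Moreover, the construction in Lemma~\ref{lem:gap} is an addition chain for the exponents in $W(y)$,
and every such chain of length $t$ gives an SLP for $W(y)$ of size $t+\Ocomp(p)$.
So under the same assumption the ratio $\Ocomp(\log N/\log\log N)$ of Yao's method, where $N$ is the sum of the given numbers,
is also optimal up to a constant factor, even when the numbers are written in unary.

\end{document}
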